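# Uniqueness of tangent cones for stationary integral varifolds outside a set of codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a stationary integral $m$-varifold has a unique tangent cone at every point outside a set of Hausdorff dimension at most $m-3$, and that the rescalings converge there at a logarithmic rate. Nothing is assumed about codimension, multiplicity, stability or minimality. The proof is dynamical. It rests on a Łojasiewicz inequality for the density near an arbitrary cone with an $(m-2)$-dimensional spine.

## 1. Introduction

This paper concerns the asymptotics of critical points of area at their singularities. Let $3\le m<N$, and let $V$ be an integral $m$-varifold in an open set $U\subset\mathbb R^N$, with weight $\mu$ and tangent planes $T$. We identify a plane with the orthogonal projection onto it, and write $u^\perp=u-Tu$ and $\nabla^V=T\nabla$. We assume that $V$ is stationary:
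$$\int \operatorname{div}_TZ\,d\mu=0\qquad\text{for all }Z\in C^1_c(U;\mathbb R^N).\tag{1.1}$$
Consider the smoothed density ratio
$$\Theta(p,r):=c_mr^{-m}\int\big(1-|X-p|^2/r^2\big)_+^3\,d\mu ,$$
normalized to equal $1$ for a plane through $p$. By (1.1),
$$r\,\partial_r\Theta(p,r)=6c_mr^{-m-2}\int\big(1-|X-p|^2/r^2\big)_+^2\,|(X-p)^\perp|^2\,d\mu .\tag{1.2}$$
Hence the density $\Theta(p)=\Theta(p,0+)$ exists, and the rescalings $(V-p)/r$ converge to cones along subsequences. Whether the limit can depend on the subsequence is a basic open question of the theory, cf. [DL, §15].

### 1.1. Main results

Our first theorem answers this question up to codimension three.

**Theorem 1.1.** *There is a set $\mathcal B\subset U$ with $\dim_{\mathcal H}\mathcal B\le m-3$ such that $V$ has a unique tangent cone $\mathbf C_p$ at every $p\in\operatorname{spt}\mu\setminus\mathcal B$. For $\varphi\in C^1_c(B_1)$ and small $r$,*
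$$\Big|r^{-m}\int\varphi\Big(\frac{X-p}{r}\Big)d\mu-\int\varphi\,d\|\mathbf C_p\|\Big|\le C_p\|\nabla\varphi\|_\infty|\ln r|^{-\alpha}.$$
*The exponent $\alpha>0$ depends only on $N$ and on an upper bound for $\Theta(p)$.*

The theorem extends to varifolds with mean curvature in $L^q$, $q>m$, and hence to Riemannian manifolds, cf. Section 6. We do not decide whether $\mathcal B$ can be nonempty.

Theorem 1.1 is deduced from the following inequality.

**Theorem 1.2.** *For every $N$ and $\Lambda$ there are a finite set $\mathcal D\subset\mathbb R$ and constants $\theta\in(0,1)$ and $C$ with the following property. If $V$ is a stationary integral $m$-varifold in $B_{10}$ with $\mu(B_{10})\le\Lambda$, and $e_1,\dots,e_{m-2}$ are orthonormal, then*
$$\operatorname{dist}\big(\Theta(0,1),\mathcal D\big)^{2-\theta}\le C\int_{B_{10}}\Big(|X^\perp|^2+\sum_{i=1}^{m-2}|e_i^\perp|^2\Big)d\mu .$$

The right side vanishes when $V$ is the product of $\mathbb R^{m-2}$ and the cone over a geodesic net. The net may have arbitrary junctions and multiplicities.

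### 1.2. Main ideas of the proof

We start from Shi's dynamical approach to the parabolic Signorini problem [Sh]. One passes to conformal coordinates and seeks a discrete decay inequality for the monotone energy. If it fails, the dissipation is negligible, so normalized differences converge to time-independent solutions of a linearized problem, and these can be classified. No competitor is used, and [Sh] suggests that the method may therefore apply to critical points.

In our setting there are $m-1$ time variables, and the evolving object is a one-dimensional link in a sphere. Let $\delta^2$ be the dissipation. Time-independent blow-ups turn out to be systems of particles whose collisions conserve momentum and energy. Such a system has finitely many collisions. Repeating the blow-up, we show that a bounded number of great circles covers the link, with an error slightly below $\sqrt\delta$. The link can then be replaced by a net with boundedly many edges, to which finite-dimensional subanalytic geometry applies.

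One difficulty is specific to $m\ge3$. Two sheets at distance $a$ can be joined by a neck that costs only $a^m\ll a^2$ in energy, so the sheets cannot be separated. We therefore use two time windows. A very short window contains no necks of the relevant size, and it yields the bound on the complexity. A long window yields an accurate balance of forces, once the energy between the sheets has been estimated.

### 1.3. Known results

Uniqueness holds if one tangent cone has multiplicity one and an isolated singularity [AA2, S1]. For multiplicity one classes, Simon proved uniqueness almost everywhere on the top singular stratum [S2, S3]. Polyhedral cones are treated in [CES] under a no-holes condition. For area-minimizing currents, uniqueness is known everywhere in dimension two [W1] and $\mathcal H^{m-2}$-almost everywhere in general [KW, DMS]. Without integrality it can fail [Ko].

For general stationary integral varifolds, Naber and Valtorta [NV] showed that the singular strata are rectifiable and that the plane of symmetry is unique almost everywhere on each stratum. This does not determine the cone. The recent preprint [O] bounds the dimension of the singular set by $m-1$. To our knowledge, $m-1$ was also the best bound for the dimension of the non-uniqueness set. We do not use [NV] or [O].

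Several ingredients have earlier sources.

- Averaging the density drop over nearby points goes back to [S3, NV].
- The counting in Lemma 5.1 is in the spirit of the local entropy averages of [HS].
- Lemma 2.3 is a version of Allard's strong constancy lemma [A2].
- Lemma A.1 uses the moment of inertia, as is classical for hard balls [Va].
- Lemma A.2 is a gradient inequality of Łojasiewicz–Kurdyka type [Ku].

A statement analogous to Theorem 1.1 for the thin obstacle problem is proved in [FS].

Section 2 introduces the coordinates and the averaged links. Section 3 bounds the complexity of the link, and Section 4 proves Theorem 1.2. Theorem 1.1 is proved in Section 5, and mean curvature is added in Section 6. The appendix contains two finite-dimensional lemmas.

## 2. Conformal coordinates and averaged links

We use Allard's monotonicity formula and his compactness and rectifiability theorems [A1]. We also use the following two results.

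- A stationary integral $1$-varifold is a locally finite union of geodesic arcs with integer multiplicities [AA1]. We call it a *net*.
- The points at which no tangent cone is invariant under an $(m-2)$-dimensional space of translations form a set of dimension at most $m-3$. This is Almgren's stratification, cf. [W2].

Write $X=(x,z)\in\mathbb R^{N-m+2}\times\mathbb R^{m-2}$, and let $S$ be the unit sphere of the first factor. Put
$$\xi=x/|x|\in S,\qquad t=(\ln|x|,z)\in\mathbb R^{m-1},\qquad \tilde\mu=|x|^{-2}\mu .$$
Let $e_0=\xi$, let $e_1,\dots,e_{m-2}$ be the standard basis of the second factor, and set $v^2=\sum_{i\ge0}|e_i^\perp|^2$. The function $v$ plays the role of the time derivative. Until the proof of Theorem 1.2 we assume:

**(A)** $V$ is stationary and integral in $\{x\neq0,\ |t|<1\}$, with mass at most $\Lambda$.

**(B)** $\int_{\{|t|<\ell\}}v^2d\mu\le\delta^2\ell^{m-1}$ for all $0<\ell\le1$.

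Here $\delta>0$ is small, and we put $M:=\ln(1/\delta)$. Constants $c,C$ do not depend on $\delta$. By monotonicity, $c\ell^m\le\mu(B_\ell(X))\le C\ell^m$ for $X\in\operatorname{spt}\mu$ with $|t(X)|\le\frac12$ and $\ell\le\frac1{10}$. A *bump of size $d$* is a function supported in a set of diameter at most $Cd$, with $|\nabla^k\varphi|\le Cd^{-k}$ for $k\le4$.

The space $T\cap T_\xi S$ contains a unit vector $\nu$, which we choose measurably. The projection $T-\nu\otimes\nu$ has trace $v^2$ on $T_\xi S$. Hence, for unit vectors $u,u'\in T_\xi S$,
$$Tu\cdot u'=(u\cdot\nu)(u'\cdot\nu)+O(v^2),\quad Te_i\cdot e_k=\delta_{ik}+O(v^2),\quad |Te_i\cdot u|\le v|u\wedge\nu| .\tag{2.1}$$

We identify an oriented great circle $\Pi\subset S$ with its plane. It has a unit bivector $\omega$, an angular coordinate $\vartheta$ and a rotation field $\Omega$. We put
$$y=\Pi^\perp\xi,\qquad \dot y=\Pi^\perp\nu,\qquad\tau^2=|y|^2+|\dot y|^2,\qquad\Phi=(\vartheta,t),$$
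adding the subscript $\Pi$ when needed. With $\nabla$ the connection on $S$, and for any function $\Psi(y)$,
$$\begin{gathered}\Omega\cdot\nu=\langle\xi\wedge\nu,\omega\rangle=(1-|y|^2)\,\partial_\nu\vartheta,\qquad 1-(\Omega\cdot\nu)^2\le\tau^2,\\ \nu\cdot\nabla_\nu\Omega=0,\qquad \nu\cdot\nabla_\nu\nabla[\Psi(y)]=D^2\Psi(\dot y,\dot y)-y\cdot D\Psi .\end{gathered}\tag{2.2}$$

**Lemma 2.1.** *Let $Y$ be a vector field and $G$ a function on $S$, and let $\zeta$ have compact support. Then*
$$\Big|\int\zeta(t)\,\nu\cdot\nabla_\nu Y\,d\tilde\mu\Big|\le C\int|\zeta|v^2|\nabla Y|+(|\zeta|+|\nabla\zeta|)\,v\,|Y\wedge\nu|\;d\mu,\tag{2.3}$$
$$\Big|\int\nabla\zeta(t)\,G\,d\tilde\mu\Big|\le C\int|\zeta|\,v\,|\nabla G|+(|\zeta|+|\nabla\zeta|)\,v^2|G|\;d\mu .\tag{2.4}$$
*If $G$ is supported in $\{|y|\le\frac34\}$, then also*
$$\Big|\int\nabla\zeta(\Phi)\,G\,d\tilde\mu\Big|\le C\int|\zeta||\nabla^VG|+(|\zeta|+|\nabla\zeta|)(\tau^2+v^2)|G|\;d\mu .\tag{2.5}$$

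*Proof.* For (2.3), test (1.1) with $\zeta(t)Y(\xi)/|x|$ and use (2.1).

Let $E_0=x/|x|^2$ and $E_i=e_i/|x|^2$ for $i\ge1$. By (2.1), $\operatorname{div}_TE_i=O(v^2)$ and $\nabla^Vt_k\cdot E_i=|x|^{-2}\delta_{ik}+O(v^2)$. Testing with $\zeta GE_i$ gives (2.4). By (2.2), the same relations hold with errors $O(\tau^2+v^2)$ after adding the field $\Omega/|x|$ and the coordinate $\vartheta$. This gives (2.5). ∎

Fix a smooth radial $\chi\ge0$ of integral one that is positive exactly on the open unit ball. Let $\chi_\sigma$ be its rescaling to radius $\sigma$, again of integral one. We use this notation in every dimension. The *averaged link* $W_{\sigma,t'}$ is the $1$-varifold on $S$ defined by
$$\int\mathcal I\,dW_{\sigma,t'}=\int\mathcal I(\xi,\nu)\,\chi_\sigma(t-t')\,d\tilde\mu .$$
We write $W_\sigma=W_{\sigma,0}$ and $W_*=W_{\delta^2}$. Since $|\nabla\chi|^2\le C\chi$, (2.3) and (B) give
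$$\Big|\int\nu\cdot\nabla_\nu Y\,dW_\sigma\Big|\le C\frac\delta\sigma\|Y\wedge\nu\|_{L^2(W_\sigma)}+C\delta^2\sup_{\operatorname{spt}W_\sigma}|\nabla Y| .\tag{2.6}$$

**Lemma 2.2.** *Let $\delta^{7/4}\le\ell\le\frac1{10}$ and $\delta^2\le\sigma\le\ell$. Let $G$ be $1$-Lipschitz and supported in a ball $B_\ell\subset S$. Then $W_\sigma(B_\ell)\le C\ell$, and*
$$\Big|\int G\,d(W_\sigma-W_*)\Big|\le C(\sigma\delta\sqrt\ell+M\delta^2\ell),\qquad\big|\|G\|_{L^2(W_\sigma)}-\|G\|_{L^2(W_*)}\big|\le CM\delta\ell .\tag{2.7}$$
*Moreover, $|W_{1/10}(S)-W_*(S)|\le CM\delta^2$.*

*Proof.* Let $n$ be an upper bound for $\sigma^{1-m}\int_{\{|t-t'|<\sigma\}}v^2d\mu$ over the windows considered. Since $\sigma\partial_\sigma\chi_\sigma=-\operatorname{div}(t\chi_\sigma)$, (2.4) gives
$$\sigma\Big|\nabla_{\sigma,t'}\int G\,dW_{\sigma,t'}\Big|\le C\sigma\sqrt n\,\|\nabla G\|_{L^2(W_{\sigma,t'})}+Cn\sup|G| .\tag{2.8}$$
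Applied to $G^2$, this yields
$$\sigma\Big|\nabla_{\sigma,t'}\Big(\int G^2dW_{\sigma,t'}+n\ell^2\Big)^{1/2}\Big|\le C(\sigma+\ell)\sqrt n .\tag{2.9}$$
Take $t'=0$ and $n=\delta^2$, and integrate in $\sigma$. Then (2.9) gives the second estimate in (2.7). It also gives the mass bound, which holds for $\sigma=\ell$ by monotonicity. The remaining claims follow from (2.8). ∎

Integrality enters through the next lemma.

**Lemma 2.3.** *Let $\mathcal Q=\{|\vartheta-\vartheta_0|<\rho,\ |t|<\rho\}$ with $\rho\le\frac12$. Let $Z\subset\{|y|\le\frac12\}$ be open and closed in $\operatorname{spt}\mu\cap\Phi^{-1}(\mathcal Q)$. There is an integer $Q$ such that*
$$\Big|\int_Z\zeta(\Phi)\,d\tilde\mu-Q\int\zeta\Big|\le C\int_Z(\tau^2+v^2)\,d\mu$$
*for all bumps $\zeta$ of size $\rho$ supported in $\frac34\mathcal Q$.*

*Proof.* Rescale to $\rho=1$, and call the integral on the right $\mathcal E$. Let $k$ be the integer-valued multiplicity function of $\Phi|_Z$. By the area formula, $k\,d\Phi$ differs from $\Phi_\#(\tilde\mu\llcorner Z)$ by a measure of mass at most $C\mathcal E$. By (2.5), $\nabla k=\operatorname{div}A+f$, where $A$ and $f$ are measures of mass at most $C\mathcal E$.

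Let $u$ be the Newtonian potential of $\operatorname{div}\operatorname{div}A+\operatorname{div}f$. Then $|\int\zeta u|\le C\mathcal E$. The function $k-u$ is harmonic, and its gradient is at most $C\mathcal E$ on $\frac34\mathcal Q$. By the weak $(1,1)$ estimate for singular integrals, $|u|\le C\mathcal E$ on a subset of $\frac34\mathcal Q$ of positive measure. So $k-u$ is within $C\mathcal E$ of one integer on all of $\frac34\mathcal Q$. ∎

## 3. The complexity of the link

Fix $\kappa=\frac1{10m}$. For $\delta^{3/2}\le L\le1$ put
$$\epsilon=\delta/\sqrt L,\qquad r=L\epsilon^{1/2-\kappa},\qquad w=L\epsilon^{1/2+\kappa}.$$
Thus $\epsilon\le\delta^{1/4}$, and
$$\delta/r=wL^{-3/2},\qquad\delta^2/w\le(w/L)^2,\qquad\delta\sqrt L\le\epsilon^{1/4}w,\qquad r^{3/2}\delta\le w^2 .\tag{3.1}$$
Let $\Sigma=\Sigma_L$ be the image of $\operatorname{spt}\mu\cap\{|t|\le2r\}$ under $\xi$, and let $W=W_r$. The goal of this section is the following.

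**Proposition 3.1.** *There is $K=K(N,\Lambda)$ such that, for small $\delta$ and all $L$ as above and $p\in S$, the set $\Sigma_L\cap B_{10L}(p)$ lies within $M^2w$ of a union of $K$ great circles.*

### 3.1. Sheets

**Lemma 3.2.** *We have $c\ell\le W(B_\ell(q))\le C\ell$ for $q\in\Sigma$ and $w\le\ell\le L/10$. If $\delta_j\to0$ and $w_j\ll\ell_j\le L_j/10$, then the links $W_j$, rescaled by $1/\ell_j$ around any points, subconverge to a net. The rescaled sets $\Sigma_j$ converge to its support.*

*Proof.* For $|t'|\le2r$, deform $W_{\ell,t'}$ into $W$ by first changing $\sigma$ and then $t'$. Along this path we may take $n=C(r/w)^{m-1}\delta^2$ in (2.9). So $\|G\|_{L^2}$ changes by at most
$$CM(r/w)^{(m+1)/2}\delta\ell\le\epsilon^{1/2}\ell^{3/2}.$$
The mass bounds for $\mu$ therefore pass to $W$.

The limit of $W_j$ is stationary by (2.6) and (3.1). It is rectifiable by the lower mass bound. The corresponding limit of $V_j$ is integral and has $v=0$, so it has an integral one-dimensional cross-section. By the estimate above, this cross-section has the same weight as the limit of $W_j$. ∎

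Fix a great circle $\Pi_*$ with angular coordinate $s$. Below, $\eta>0$ is a small constant, arcs $I,J\subset\Pi_*$ have length at most $\eta L$, and circles $\Pi$ satisfy $|\omega_\Pi-\omega_{\Pi_*}|\le\eta$. We write $I'\prec I$ if $I'\subset I$ and both $|I'|$ and $\operatorname{dist}(I',\partial I)$ exceed a fixed fraction of $|I|$. The constants, including $\eta$, may depend on this fraction.

A *piece over $I$* is a subset $Z\subset\{|y_{\Pi_*}|\le\eta\}$ of $\Sigma\cap\{s\in I\}$ at distance more than $w$ from the rest of $\Sigma\cap\{s\in I\}$. Estimate (2.6) applies to each piece separately.

The lower bound of Lemma 3.2 also holds for each piece, in balls lying over $I$. At radius $w$ this is clear. It passes to larger radii by the monotonicity argument, where (2.6) produces the total error
$$C\int_w^L\big(wL^{-3/2}\rho^{-1/2}+\delta^2\rho^{-2}\big)d\rho\le Cw/L .$$

Let $\chi_I$ be the copy of $\chi$ supported on $I$. The *excess* and the *flux* of a piece are
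$$E_\Pi(I)=\frac1{|I|}\int_{Z\cap\{s\in I\}}\tau_\Pi^2\,dW,\qquad\mathbf F(I)=\int_Z\chi_I(s)\,\partial_\nu s\;\xi\wedge\nu\;dW .$$
Let $I',I''\subset I$ have length at least $w$. Test (2.6) with a rotation field times the primitive of $\chi_{I'}-\chi_{I''}$. If $W(Z)\le C|I|$, this gives $|\mathbf F(I')-\mathbf F(I'')|\le Cw/|I|$. In all cases it gives
$$|\langle\mathbf F(I')-\mathbf F(I''),\omega_\Pi\rangle|\le C\frac w{|I|}\Big(E_\Pi(I)^{1/2}+\frac w{|I|}\Big).\tag{3.2}$$

A piece over $I$ is an *$(a,\Pi)$-sheet* if $|y_\Pi|\le a$ on it and $y_\Pi$ oscillates by at most $a|I|$.

**Lemma 3.3.** *Let $Z$ be an $(a,\Pi)$-sheet over $I$ with $w/|I|\le a\le\eta$, and let $I'\prec I$. Then $E_\Pi(I')\le Ca^2$. There is an integer $Q\ge0$ such that*
$$\Big|\int_Z\varphi(\vartheta)\,dW-Q\int\varphi\Big|\le Ca^2|I|\tag{3.3}$$
*for bumps $\varphi$ of size $|I|$ whose support in $Z$ lies over $I'$. Put $D_{\Pi'}(I'):=Q-\langle\mathbf F(I'),\omega_{\Pi'}\rangle$. Then*
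$$|\mathbf F(I')-Q\omega_\Pi|\le Ca,\qquad\Big|D_{\Pi'}(I')-\tfrac Q2|\omega_\Pi-\omega_{\Pi'}|^2\Big|\le Ca\big(a+|\omega_\Pi-\omega_{\Pi'}|\big).\tag{3.4}$$

*Proof.* Let $\ell=|I|$, and let $y_0$ be a value of $y$ on $Z$. Test (2.6) with $\psi^2\nabla|y-y_0|^2$, where $\psi$ is a cutoff. By (2.2) and (3.1), this gives the excess bound. It holds for every $W_\sigma$ with $c\min(\ell,r)\le\sigma\le2r$.

The argument for (3.2) also applies to functions of $\vartheta$. Hence, up to $O(a^2)$, the integral $\int_Z\varphi(\vartheta)\,\partial_\nu\vartheta\;\Omega\cdot\nu\,dW$ is the same for all $\varphi\ge0$ of integral one with $\varphi\le C/w$, and it equals $\langle\mathbf F(I'),\omega_\Pi\rangle$. We claim that it is within $Ca^2$ of an integer.

If $\ell\ge Cr$, choose an arc of length $3r$ over which the average of $\tau^2+v^2$ in $\{|t|<3r/2\}$ is at most $Ca^2$, and apply Lemma 2.3 there.

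If $\ell\le Cr$, use (2.8) to pass from $W$ to $W_{c\ell}$. For a bump of size $\ell$, the error is at most $C(r\delta\ell^{-1/2}+M\delta^2)\le Cw^2/\ell\le Ca^2\ell$. Now apply Lemma 2.3.

This proves the claim and (3.3). Since $\partial_\nu\vartheta\;\xi\wedge\nu=\omega_\Pi+O(\tau)$, we get the first estimate in (3.4). The second follows by writing $\omega_{\Pi'}=\omega_\Pi+(\omega_{\Pi'}-\omega_\Pi)$. ∎

We call $Q$ the *multiplicity*. It is positive if $Z$ has a point over $I'$. We extend $Q$ and $D_\Pi$ additively to disjoint unions of sheets.

**Lemma 3.4.** *Let $Z$ be a piece over $I$ with $E_\Pi(I)+w^2/|I|^2\le a^2\le\eta$. Over any $I'\prec I$, it is a finite disjoint union of $(Ca,\Pi)$-sheets.*

*Proof.* Let $\ell=|I|$, and let $q\in Z$ lie over $I'$. Let $\mathsf m$ be the mass of $Z$ in the box
$$\{|\vartheta-\vartheta(q)|<c\ell,\ |y-y(q)|<3a\ell\}.$$
Choose a cutoff $u(y)$ for this box that equals $1$ for $|y-y(q)|\le2a\ell$. Test (2.6) with $u\,\Omega$ times the primitive of $\chi_{4a\ell}-\chi_{c\ell}$, both centered at $\vartheta(q)$.

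The term with $\chi_{4a\ell}$ is at least $c-Ca$, by the lower mass bound and the excess bound. The term with $\chi_{c\ell}$ is at most $C\mathsf m/\ell$. The term with $\partial_\nu u$ is at most $C(\mathsf m/\ell)^{1/2}$. Hence $\mathsf m\ge c\ell$.

Since $\tau\ge|y|$, it follows that $|y(q)|\le Ca$. By the upper mass bound, the values of $y$ within distance $\ell$ of $y(q)$ are covered by $C$ balls of radius $Ca\ell$. So the components of the $2a\ell$-neighborhood of the set of values have diameter at most $Ca\ell$. These components define the sheets. ∎

Applying the lemma on a slightly larger arc, we may assume that all these sheets have positive multiplicity. If the total multiplicity is $Q$, then (3.4) gives
$$|D_\Pi(I')|\le CQ\big(E_\Pi(I)+w^2/|I|^2\big).\tag{3.5}$$

### 3.2. Blow-up and conservation of the excess

Let $f$ be a continuous $Q$-valued function on an open interval. A *part* of $f$ is a continuous $Q'$-valued function $h$ on a subinterval where $f=h+\tilde h$, with the graphs of $h$ and $\tilde h$ disjoint. We allow $\tilde h$ to be empty. A point is *regular* for $h$ if nearby $h$ is a sum of parts whose graphs are single curves.

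We call $f$ a *collision system* if the following hold.

- Every part whose graph is a single curve is affine.
- For every part $h$, the sums $\sum h_i'$ and $\sum|h_i'|^2$ take the same values at all its regular points.

By Lemma A.1, a collision system has only finitely many non-regular points.

**Proposition 3.5.** *Let $a_j,\lambda_j\to0$, with $w_j=o(a_j\lambda_j)$ and $\Pi_j-\Pi_{*,j}\to0$. Let $y_j/a_j\to\bar y$, and use the coordinates*
$$\big((s-s_j)/\lambda_j,\ (y_{\Pi_j}-y_j)/(a_j\lambda_j)\big).$$
*Suppose that in these coordinates the pieces $Z_j$ lie over arcs converging to an open interval, are locally bounded, and have multiplicity $Q$. Then a subsequence converges locally in the Hausdorff sense to the graph of a collision system $f$. On regular intervals,*
$$D_{\Pi_j}/a_j^2\to\tfrac12\sum_{i=1}^Q\big(|\bar y|^2+|f_i'|^2\big).\tag{3.6}$$

*Proof.* We drop the index $j$. Let $\Gamma$ be a Hausdorff limit. By Lemma 3.3, the excess over an arc of length $\rho\lambda$ is at most $Ca^2/\rho$. By Lemma 3.4, each fiber of $\Gamma$ is then covered by $Q$ sets of diameter $C\sqrt\rho$. Since $\rho$ is arbitrary, each fiber has at most $Q$ points.

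Every point of $\Gamma$ therefore has arbitrarily small product neighborhoods that cut a sheet out of $Z$. These sheets have positive multiplicities, which are constant along a diagonal subsequence. So $\Gamma$ is the graph of a continuous $Q$-valued function $f$, and parts of $f$ correspond locally to sheets in $Z$.

Suppose the graph of a part $h$ is a single curve. Let $u\perp\Pi$ be a unit vector and $\varphi$ a bump of size $\lambda$. On the corresponding sheet, test (2.6) with
$$Y=\varphi(\vartheta)\nabla(y\cdot u)-\varphi'(\vartheta)\big((y-y_j)\cdot u\big)\Omega .$$
By (2.2), the terms containing $\dot y$ cancel up to a factor $|y|^2$. We obtain $\int\varphi''\,(y-y_j)\cdot u\,dW=o(a)$. By (3.3), $h$ is affine.

Consider a branch with slope $\beta$ over a regular interval. Its sheet is an $(o(a),\Pi')$-sheet, where $\Pi'$ is a great circle tangent to the branch. For a suitable orthonormal basis $u_1,u_2$ of $\Pi$,
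$$\omega_{\Pi'}=\omega_\Pi+a(\bar y\wedge u_2+u_1\wedge\beta)+o(a).$$
By (3.4), the flux of a part determines $\sum h_i'$, and (3.6) holds for each part. The flux is constant up to $o(a)$, and $D_\Pi$ is constant up to $o(a^2)$ by (3.2). This gives both conservation laws. ∎

We can now reverse (3.5). From here on, constants may also depend on a bound for the multiplicity.

**Proposition 3.6.** *Let $Z$ be a piece over $I$ with $E_\Pi(I)\le\eta$. If $I',I''\subset\frac12I$ have length at least $w/\eta$, then*
$$E_\Pi(I')\le C\big(|D_\Pi(I'')|+w^2/|I'|^2\big).$$

*Proof.* We omit the subscript $\Pi$.

*(i).* We first show that
$$E(\tfrac12I)\le\tfrac18E(I)+C\big(|D(\tfrac12I)|+w^2/|I|^2\big)\tag{3.7}$$
if $\eta$ is small. Otherwise there are counterexamples with $\eta\to0$ and $C\to\infty$. With $a^2=E(I)$, both $D$ and $w^2/|I|^2$ are then $o(a^2)$.

Decompose $Z$ into sheets and apply Proposition 3.5 to each. By (3.2) and (3.6), every limit has $\bar y=0$ and vanishing slopes. Thus $Z$ is a union of $(o(a),\Pi)$-sheets over $\frac34I$. Lemma 3.3 gives $E(\frac12I)=o(a^2)$, a contradiction.

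*(ii).* By (3.2) and (3.5), $|D|\le C(E(I)+w^2/|I|^2)$ on all subarcs of length at least $w$. In particular, the multiplicity is unchanged on subarcs with small excess. Iterating (3.7) on concentric arcs gives
$$E(I')\le C\big(E(I)+w^2/|I'|^2\big)\tag{3.8}$$
for all $I'\subset\frac78I$ with $w/|I'|$ small. So (3.7) applies on all these arcs.

*(iii).* Let $G(\rho)=\rho E(\rho I)$ and $\frac58\le\rho<\rho'\le\frac34$. Cover $\rho I$ by the middle halves of arcs of length $\frac12(\rho'-\rho)|I|$ contained in $\rho'I$. Summing (3.7), and using (3.2) on $\rho'I$, we get
$$G(\rho)\le\tfrac12G(\rho')+C|D(I'')|+\frac{Cw^2}{(\rho'-\rho)^2|I|^2}.$$
If the arcs are too short for (3.7), this inequality is trivial. Iteration gives $G(\frac58)\le C(|D(I'')|+w^2/|I|^2)$. Now apply (3.8) with $\frac58I$ in place of $I$. ∎

Put $\bar w=Mw$. An arc $I$ is *admissible* for $J$ if $|I|\ge\bar w$ and $20I\subset J$.

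**Corollary 3.7.** *Let $Z$ be a piece of multiplicity $Q$ over $J$. Assume that $E_{\Pi_*}(I)\le\eta$ whenever $\bar w\le|I|=\operatorname{dist}(I,\partial J)$. Then, for admissible $I,I'$,*
$$E_\Pi(I')\le C\big(E_\Pi(I)+w^2/\min(|I|,|I'|)^2\big).\tag{3.9}$$
*Let $\mathcal Y(\sigma)$ be the set of values of $y_\Pi$ on $Z$ over the admissible arc of length $\bar w$ centered at $\sigma$. It is covered by $Q$ balls of radius $\bar w$. If $E_\Pi(I)+w^2/|I|^2\le a^2$ for one admissible $I$, then*
$$d_{\mathcal H}\big(\mathcal Y(\sigma),\mathcal Y(\sigma')\big)\le C(a|\sigma-\sigma'|+\bar w).\tag{3.10}$$

*Proof.* By (3.8), the excess is small on all admissible arcs and their doubles. Two admissible arcs can be joined by a chain of overlapping admissible arcs whose lengths first increase and then decrease geometrically.

By (3.2) and Proposition 3.6, $|D_\Pi|^{1/2}$ changes by at most $Cw/\ell$ between neighbors of length comparable to $\ell$. Summing along the chain, and using (3.5) and Proposition 3.6 at its two ends, gives (3.9).

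By Lemma 3.4 and (3.9), the sets of heights over neighboring arcs are at distance at most $C(a\ell+w)$. The chain has at most $CM$ arcs, which gives (3.10). The covering of $\mathcal Y(\sigma)$ is again Lemma 3.4. ∎

### 3.3. Covering by great circles

We consider sequences with $\delta\to0$, omit the index, and pass to subsequences freely. A sequence of sets is *covered* if it lies within $O(\bar w)$ of boundedly many great circles. A *strand* is a sequence of pieces of fixed multiplicity over arcs $J$, such that $E_{\Pi_*}(I)\to0$ uniformly for $|I|\ge\bar w$ and $3I\subset J$.

**Lemma 3.8.** *The part of a strand at distance at least $10\bar w$ from the ends of $J$ is covered.*

*Proof.* We use induction on the multiplicity $Q$. Let $I_0$ be the largest admissible arc. Choose $\Pi$ to minimize $E_\Pi(I_0)$, and put $a^2=E_\Pi(I_0)+w^2/|I_0|^2$.

*(i).* Over an arc of length $\ell=O(\bar w/a)$, the heights stay within $O(\bar w)$ of $Q$ constants, by (3.10). These constants are $O(a+\bar w/\ell)$. So the corresponding curves are within $O(\bar w)$ of great circles, and this part of the strand is covered. In particular, margins of length $O(\bar w)$ can be ignored when we subdivide $J$. We may also assume $|J|\gg\bar w/a$.

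Let $\sigma_0$ minimize $\operatorname{diam}\mathcal Y(\sigma)$ up to $\bar w$, and put
$$\lambda=\big(\bar w+\operatorname{diam}\mathcal Y(\sigma_0)\big)/a .$$
The strand is covered over every arc of length $O(\lambda)$. If $\lambda=O(\bar w/a)$, this was just shown. Otherwise every $\mathcal Y(\sigma)$ splits into two sets at distance at least $ca\lambda\gg\bar w$. By (3.10), the strand then splits over every arc of length $c'\lambda$, and the induction hypothesis applies.

*(ii).* It remains to treat the region $s-\sigma_0\ge A\lambda$ for one large constant $A$, when its length is much larger than $\lambda$. The other side is symmetric. Set $\sigma_0=0$.

By (3.9) and (3.10), Proposition 3.5 applies at scale $\lambda$ around a point of $\mathcal Y(0)$. It gives a collision system on $(0,\infty)$. After its last collision, this system consists of disjoint lines.

The lines do not all have the same slope. Otherwise $E_{\Pi'}=o(a^2)$ on an arc of length $\lambda$ for some $\Pi'$, and (3.9) would contradict the choice of $\Pi$.

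For each slope, take the great circle $\Pi_i$ through the base point with that slope. For small $c_1$, the wedges $\{|y_{\Pi_i}|\le c_1as\}$ are disjoint. For large $A$, they contain the strand over a maximal arc $(A\lambda,s_1)$ with $s_1\gg\lambda$.

The part in each wedge is a strand with $E_{\Pi_i}=o(a^2)$ on an arc of length $\lambda$. By (3.10), it satisfies
$$|y_{\Pi_i}|\le Ca\lambda+o(a)s$$
up to $s_1-10\bar w$, with $C$ independent of $A$. By (3.10) for the whole strand, this bound extends beyond $s_1$ unless $s_1$ is within $O(\bar w)$ of the end of $J$. So for large $A$, the strand splits over the whole region, and the induction hypothesis applies. ∎

*Proof of Proposition 3.1.* If the proposition fails, there is a sequence with $\delta\to0$ for which no subsequence of $\Sigma\cap B_{10L}(p)$ is covered. By Lemma 3.2, it suffices to prove the following claim and use a finite cover.

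*Suppose that $R\gg\bar w$, and that in $B_{4R}(p)$ the rescaled links converge to a star of rays from the center, with total multiplicity $k$. Then $\Sigma\cap B_R(p)$ is covered.*

We use induction on $k$. If the star is a line, then (3.8) shows that we have a strand, and Lemma 3.8 applies. Otherwise the star has at least three rays.

Fix a small angle $\beta$. For $q\in B_{\beta R}(p)$, move the star to $q$ by the smallest rotation. Let $\rho(q)$ be the least $\rho\ge\bar w$ such that $\Sigma\cap B_{3R}(q)\setminus\overline{B_\rho(q)}$ lies in the cones of angle $\beta$ around the moved rays. Choose $q$ with $\rho:=\rho(q)\le2\inf\rho(\cdot)$.

Then $\rho=o(R)$. Also $|q-p|=o(R)$, since otherwise two different rays of the limit would lie in one cone.

In each cone, Lemma 3.3 gives the hypothesis of Corollary 3.7 on the arc $(\frac32\rho,2R)$. By (3.9) we obtain a strand, which is covered. By (3.10), its height at distance $s$ from $q$ is $O(\rho)+o(s)$. If $\rho=O(\bar w)$, we are done.

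Otherwise, blow up at $(q,\rho)$. Outside a ball, the limit net consists of half-lines parallel to the rays of the star, with the same total multiplicities. If the rays at one of its points had total multiplicity $k$, then by monotonicity it would be a translate of the star. A nearby center $q'$ would then have $\rho(q')=o(\rho)$, contrary to the choice of $q$.

So the total multiplicity is less than $k$ at every point of the limit. The induction hypothesis and a finite cover show that $\Sigma\cap B_{3\rho}(q)$ is covered. ∎

## 4. The Łojasiewicz inequality

We now replace the link by finitely many geodesic arcs. For oriented arcs $\gamma$ with bivectors $\omega_\gamma$ and endpoints $q_\gamma^\pm$, put
$$\mathcal F(f)=\sum_\gamma\omega_\gamma\big(f(q_\gamma^+)-f(q_\gamma^-)\big).$$
This encodes the first variation of the total length. We write $[f]_{1/2}$ and $[f]_1$ for the Hölder and Lipschitz seminorms.

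**Proposition 4.1.** *Assume (A) and (B) with $\delta$ small. There are at most $C$ geodesic arcs, of lengths in $(0,1]$, whose total length is $W_*(S)+O(\delta^{1+\kappa})$ and which satisfy*
$$|\mathcal F(f)|\le C\delta[f]_{1/2}+C\delta^{1+\kappa}[f]_1\qquad\text{for all Lipschitz }f:S\to\mathbb R .$$

### 4.1. A tree of balls

Let $\beta=\kappa/(50K)$, with $K$ from Proposition 3.1. We start with $L=1$ and any $p\in S$. For each pair $(p,L)$ with $L\ge\delta^{3/2}$, we make the following choices.

*Circles.* Take the circles of Proposition 3.1, and put $g=2M^2w$. While two of them satisfy $\sup_{B_{10L}(p)}|y_\Pi-y_{\Pi'}|\le\delta^{-3\beta}g$, discard one and multiply $g$ by $3\delta^{-3\beta}$. We end with a family $\mathcal G$ and a width $g\in[w,\delta^{-4K\beta}w]$ such that
$$\Delta:=\min_{\Pi\in\mathcal G}|y_\Pi|\le g/2\qquad\text{on }\Sigma_L\cap B_{10L}(p).$$

*Marked points.* For each ordered pair in $\mathcal G$, mark two antipodal points of $\Pi$ that are closest to $\Pi'$. Let $P_0$ be the set of these points. Using the principal angles between the two planes, we see that
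$$|y_\Pi(\xi)|+|y_{\Pi'}(\xi)|\ge c\,|\Pi-\Pi'|\operatorname{dist}(\xi,P_0).\tag{4.1}$$
In $B_{9L}(p)$, at distance at least $c\delta^{2\beta}L$ from $P_0$, the *tubes* $\{|y_\Pi|\le3g\}$ are therefore at least $c\delta^{-\beta}g$ apart. Enlarge $P_0$ to a set $P$ by adding, on each circle, ten equally spaced points and a nearest point to each point of $P_0$.

*Children.* Choose $\rho\in[L,2L]$ with $\operatorname{dist}(\partial B_\rho(p),P)\ge cL$, and call $B_\rho(p)$ the ball of $(p,L)$. For the first pair, we take all of $S$ instead.

Choose $L'\in[\delta^{2\beta}L,\delta^\beta L]$ so that no distance from a point of $P$ to another such point, or to a circle of $\mathcal G$, lies in $[L'/M,ML']$. The children are the pairs $(p',L')$, where $p'$ runs through a maximal $L'$-separated subset of the points of $P$ in the ball. If $L'<\delta^{3/2}$, the child is *final*, and its ball is $B_{L'}(p')$.

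The tree has at most $2/\beta$ generations, so its size is bounded. Put $b=\epsilon^{(1+\kappa)/2}$. If $g'$ is the width of a child, then
$$g,\,g'\le bL',\qquad b^2\le\delta/\sqrt L,\qquad b^2L\le\delta^{1+\kappa}.\tag{4.2}$$

Away from $P_0$, each tube has a locally constant multiplicity $Q$ by Lemma 3.3. Apply (3.3) on arcs of length $cL'$, and pass from $W_r$ to $W_*$ by (2.8). This gives
$$\Big|\int_{\rm tube}\varphi(\vartheta)\,dW_*-Q\int\varphi\Big|\le Cb^2L'\tag{4.3}$$
for bumps $\varphi$ of size $L'$ supported at distance at least $cL'$ from $P_0$.

### 4.2. Energy between the tubes

A scale $d\ge cL'$ is *permitted* at $\xi\in B_{3L}(p)$ if $d\le c_0\min(L,\operatorname{dist}(\xi,P_0))$, for a small constant $c_0$. In the next lemma, $\tau$ is taken with respect to a nearest circle of $\mathcal G$.

**Lemma 4.2.** *If $d$ is permitted at $q$, then*
$$\int_{B_d(q)\cap\{\Delta\ge g\}}\big(\tau^2+\Delta^2/d^2\big)\,dW_d\le M^C\delta^2 .$$

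*Proof.* Measure all lengths, including $y$, $\Delta$ and $g$, in units of $d$, but keep the values of $\tau$ and $v$. Put $\varepsilon=\delta/\sqrt d$. By (3.1), $g\ge\delta^{-1/16}\varepsilon$. We work in a box around $(\xi,t)=(q,0)$ of large constant size, which shrinks a bounded number of times.

Only circles near the box matter. By (4.1), each function $|y_\Pi-y_{\Pi'}|$ varies by at most a factor $2$ in the box. We call its value at $q$ a *spacing*. Also $|\tau-\tau_\Pi|\le C|y_\Pi|$.

Apply (2.7) to $(\Delta-g/2)_+$ times a cutoff. This gives
$$\int(\Delta-g/2)_+^2\,d\mu\le CM^2\varepsilon^2 .\tag{4.4}$$
For $a\ge g$, define the measure
$$\mathsf N_a=\big(v^2+\mathbf 1_{\{\Delta\ge a\}}(\tau^2+\Delta^2)\big)\mu .$$
Call $a$ *good* if $\mathsf N_a$ has mass at most $M^C\varepsilon^2$. By (4.4), a small constant $a$ is good. We need to show that $g$ is good. There are at most $K^2$ spacings, so boundedly many applications of the next two steps suffice.

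*(i). If $a$ is good, $4g\le a'\le a$, and no spacing lies in $[a'/10,20a]$, then $a'$ is good.*

Fix $\Pi\in\mathcal G$. Where $a'/2\le|y|\le4a$, we have $\Delta\ge\frac35|y|\ge g$. Let $\Psi(y)$ be $(|y|-a'/2)_+^2$, cut off between $2a$ and $4a$. Test (2.3) with $\psi^2\nabla[\Psi(y)]$.

For $|y|\le2a$, the function $\Psi$ is convex, and $D^2\Psi\ge c$ where $|y|\ge a'$. The term with $\nabla\psi$ is absorbed using the radial second derivative of $\Psi$ and (4.4). The region $|y|\ge2a$ contributes at most $C\mathsf N_a$. Summing over $\Pi$ proves (i).

*(ii). If $a\ge2g$ is good, then so is $a/2$.*

Fix $\Pi\in\mathcal G$. Choose $A\in[4a,Ca]$ with no spacing in $[A/10,10A]$. Then $\Delta\ge a$ on $\{A\le|y|\le2A\}$.

Let $X_0\in\operatorname{spt}\mu$ satisfy $a/2\le\Delta=|y|\le a$. Center $\Phi$ at $X_0$, and put
$$\mathcal Q_\rho=\{|\Phi|<\rho,\ |y|\le2A\},\qquad\mathcal E(\rho)=\int_{\mathcal Q_\rho}(\tau_\Pi^2+v^2)\,d\mu .$$
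Test (2.3) with the gradient of $|y|^2$, cut off between $A$ and $2A$. Use cutoffs of size $\rho\ge a$ in $t$ and of size $\rho'\ge\rho$ in $\vartheta$. The support has mass at most $C\rho'\rho^{m-1}$. By Young's inequality,
$$\mathcal E(\rho)\le Ca^2\rho^{m-1}/\rho'+C(\rho'/\rho)^2\,\mathsf N_a(\mathcal Q_{4\rho'}).\tag{4.5}$$

Take a product $G$ of cutoffs in the variables $|y_{\Pi'}|/a$, equal to $1$ at $X_0$ and supported in $\{\Delta\ge a/3,\ |y|\le2a\}$. Then $|\nabla^VG|\le C(\tau_\Pi+v+a)/a$. Put $\mathsf m(\rho)=\int\chi_\rho(\Phi)G\,d\tilde\mu$.

Monotonicity gives $\mathsf m(a)\ge c$, while (4.4) gives $\mathsf m(M^{-4})=o(1)$. If $a\ge M^{-4}$, then (4.4) already excludes the existence of $X_0$. By (2.5),
$$\rho|\mathsf m'(\rho)|\le Ca^{-1}\big(\rho^{2-m}\mathcal E(\rho)\big)^{1/2}+C\rho .$$
Hence $\mathcal E(\rho)\ge cM^{-2}a^2\rho^{m-2}$ for some $\rho\in[a,M^{-4}]$. Taking $\rho'=M^3\rho$ in (4.5), we find a radius $R\in[a,4/M]$ with
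$$\mathsf N_a(\mathcal Q_R)\ge M^{-C}a^2R^{m-2}.$$

Since $a$ is good and $a\ge\delta^{-1/16}\varepsilon$, this inequality fails for $R>4/M$. Take $R$ nearly maximal. Then (4.5) with $\rho=\rho'=5R$ gives
$$\mathcal E(5R)\le Ca^2R^{m-2}\le M^C\,\mathsf N_a(\mathcal Q_R).$$
Vitali's covering lemma and a sum over $\Pi$ prove (ii). ∎

We record two consequences in the original units. The first uses $g\ge\delta^{-1/16}\delta\sqrt d$. The second is (4.5) with $\rho$ and $\rho'$ comparable to $d$. On $B_d(q)$,
$$\int_{\{\Delta\ge g\}}\Big(\tau+\frac\Delta d+\frac dg\tau^2\Big)dW_d\le\delta\sqrt d,\qquad\int_{\{\Delta\le3g\}}\tau^2\,dW_d\le Cb^2d\le C\delta\sqrt d .\tag{4.6}$$

### 4.3. Center circles and balance of forces

A *test arc of size $d$* is an arc $I$ of a circle in $\mathcal G$, with length comparable to $d$, along which $d$ is permitted.

**Lemma 4.3.** *Let $I$ be a test arc of size $d$ with multiplicity $Q>0$. There is a solution $y_I$ of $y_I''+y_I=0$, with $|y_I|\le Cg$ on $I$, such that*
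$$\Big|\int_{\rm tube}\varphi(\vartheta)\,y\,dW_*-Q\int\varphi\,y_I\Big|\le C\delta d^{3/2}\tag{4.7}$$
*for all bumps $\varphi$ of size $d$ on $I$.*

We call the great circle tangent to the graph of $y_I$ at the midpoint of $I$ the *center circle*. Its bivector is $\omega_I$.

*Proof.* Let $\phi(y)$ be a cutoff between $2g$ and $3g$, and let $u\perp\Pi$. Test (2.6) for $W_d$ with $\varphi\phi\,(y\cdot u)\,\Omega$ and with $\varphi\phi\,\nabla(y\cdot u)$. By (2.2) and (4.6),
$$\int\phi\,\big(\varphi\,(\Omega\cdot\nu)\,\dot y+\varphi'y\big)\,dW_d=O(\delta\sqrt d),\qquad\int\phi\,\big(\varphi'(\Omega\cdot\nu)\,\dot y-\varphi y\big)\,dW_d=O(\delta/\sqrt d).\tag{4.8}$$
Hence $\int\phi\,(\varphi''+\varphi)\,y\,dW_d=O(\delta/\sqrt d)$.

The function $\varphi\phi y$ is $C$-Lipschitz. By (2.7), its integrals against $W_d$ and $W_*$ differ by at most $C\delta d^{3/2}$. Finally, a bump orthogonal to $\cos$ and $\sin$ has the form $d^2(\varphi''+\varphi)$ for another bump $\varphi$. These facts give (4.7), with $y_I$ determined by two fixed bumps. ∎

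**Lemma 4.4.** *Let $d\,\nabla\psi$ be a bump of size $d$, with $d$ permitted near its support. Then*
$$\Big|\sum_IQ_I\,\omega_I\,[\psi]_I\Big|\le C\delta/\sqrt d .$$
*Here $I$ runs over disjoint test arcs whose tubes contain all portions of tubes that meet $\operatorname{spt}\nabla\psi$, and $[\psi]_I$ is the increment of $\psi$ along $I$.*

*Proof.* Let $\mathcal I(\xi,\nu)=d\,\partial_\nu\psi\;\xi\wedge\nu$. Testing (2.6) with $\psi$ times rotation fields gives $\int\mathcal I\,dW_d=O(\delta\sqrt d)$.

In each tube, expand
$$\mathcal I=\mathcal I_0(\vartheta)+\mathcal I_1(\vartheta)\,y+\mathcal I_2(\vartheta)\,(\Omega\cdot\nu)\,\dot y+O(\tau^2+b^2).$$
By (4.1), $\mathcal I_0$ is $C/d$-Lipschitz on the union of the tubes. Extend it with the same bound and with support near $\operatorname{spt}\nabla\psi$. Outside the tubes, $|\mathcal I-\mathcal I_0|\le C(\tau+\Delta/d)$. By (4.6), all remainders integrate to $O(\delta\sqrt d)$.

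Evaluate $\int\mathcal I_0\,dW_d$ by (2.7) and (4.3). Evaluate the linear terms by (4.8), (2.7) and (4.7). We obtain
$$\int\mathcal I\,dW_d=\sum_IQ_I\int_I\big(\mathcal I_0+\mathcal I_1y_I+\mathcal I_2y_I'\big)\,d\vartheta+O(\delta\sqrt d).$$
Up to $O(b^2d)$, the last integral is the integral of $\mathcal I$ over the center circle. This equals $d\,\omega_I[\psi]_I$. ∎

### 4.4. The approximating net

*Proof of Proposition 4.1.*

*(i) Edges.* Intersect a circle of $\mathcal G$ with the ball of $(p,L)$, and remove the balls of the children. The components $e$ with multiplicity $Q_e>0$ are the *edges* of $(p,L)$.

By the choice of $P$, scales comparable to $L'+\operatorname{dist}(\xi,\partial e)$ are permitted at $\xi\in e$. Let $\bar y_e$ and $\omega_e$ be the data of a central test arc of size comparable to $|e|$.

On overlapping test arcs of size comparable to $d$, (4.7) shows that the functions $y_I$ differ by $O(\delta\sqrt d)$ in value and by $O(\delta/\sqrt d)$ in slope. Summing along a geometric chain, we find for every test arc $I$ of size $d$ on $e$
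$$|y_I-\bar y_e|\le C\delta\sqrt{|e|}\ \text{ on }I,\qquad|\omega_I-\omega_e|\le C\delta/\sqrt d .\tag{4.9}$$

*(ii) Junctions.* Consider the boundary of the ball of a non-final child $(p',L')$. The parent's tubes cross it almost radially. Nearby, $\operatorname{spt}W_*$ lies both in the parent's tubes and in the child's tubes.

In each family, the tubes are much farther apart than their width. By (4.3), each tube of positive multiplicity carries mass along every arc of length $cL'$. So the edges ending here fall into groups, which we call *junctions*. A junction consists of one edge of the wider family and all edges of the other family within $C\max(g,g')$ of it. Both sides have the same total multiplicity.

Use the coordinates $(\vartheta,y)$ of the wide edge, and cut the junction at the value $\vartheta_0$ where that edge meets the boundary. By (4.2), the angles in the junction are $O(b)$. So the angular coordinates of its edges agree, up to constants, within $O(b^2L')$.

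Add (4.7) over each side, with $d=cL'$. The two weighted sums of center circles agree within $C\delta\sqrt{L'}$ in height and within $C\delta/\sqrt{L'}$ in slope. With consistent orientations, (4.9) gives
$$\Big|\sum_{\rm parent}Q_e\omega_e-\sum_{\rm child}Q_e\omega_e\Big|\le C\delta/\sqrt{L'} .\tag{4.10}$$

*(iii) Arcs.* At a junction, give each narrow edge $Q_e$ copies of the point where its local center circle meets the cut. Give the wide edge all these points. At a final ball, use $Q_e$ copies of the corresponding point on the edge's own local center circle.

Each edge now has $Q_e$ points at each end. Join them by $Q_e$ geodesic arcs in any order. The mean height of each list differs from $\bar y_e$ by at most $C\delta\sqrt{|e|}$. Hence the ar�cs of $e$ satisfy
$$|\omega_\gamma-\omega_e|\le Cb,\qquad\Big|\sum_\gamma\omega_\gamma-Q_e\omega_e\Big|\le C\delta/\sqrt{|e|} .\tag{4.11}$$

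*(iv) Length.* Partition $W_*$ by symmetric smooth steps of width $cL'$ at the cuts. By (4.3), the mass assigned to $e$ is $Q_e$ times the angle between its two cuts, up to $O(b^2L)$. The total length of its arcs has the same value, up to $O(b^2L)$. The final balls have mass $O(\delta^{3/2})$. By (4.2), the total length is $W_*(S)+O(\delta^{1+\kappa})$.

*(v) First variation.* We discard errors bounded by $C\delta[f]_{1/2}+C\delta^{1+\kappa}[f]_1$.

Each list of points has diameter $O(bL)$. So (4.11) allows us to replace $\omega_\gamma$ by $\omega_e$ in $\mathcal F(f)$. The coefficients of the points of a junction are then $O(b)$, and their sum is bounded by (4.10). We may therefore move these points to the center $p'$. The same is trivially true for final balls.

What remains is a sum, over the non-final pairs $(p,L)$, of the expressions
$$\sum_{\text{children }p'}F_{p'}\big(f(p')-f(p)\big).\tag{4.12}$$
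Here $F_{p'}$ is the sum of $Q_e\omega_e$ over the edges of $(p,L)$ that end at the ball of $p'$, oriented toward it.

Let $\mathcal S$ be a set of children at distance at least $d_0$ from the other children, where $ML'\le d_0\le L$. Choose $d$ comparable to $d_0$, and smaller by a large factor, so that no distance between children lies in $[d/4,4d]$. Then $\mathcal S$ is a union of isolated clusters of diameter less than $d/4$.

For each cluster, apply Lemma 4.4 at scale $cd$ to a cutoff between the balls of radii $d$ and $2d$ around one of its points. With (4.9), this gives
$$\Big|\sum_{p'\in\mathcal S}F_{p'}\Big|\le C\delta/\sqrt{d_0} .$$

Finally, sum (4.12) by parts along a minimal spanning tree of the children. Removing a segment of length $d_0$ from this tree leaves two sets at distance $d_0$. So (4.12) is at most $C\delta[f]_{1/2}$. ∎

*Proof of Theorem 1.2.* Let $\delta_0^2$ be any positive upper bound for the integral in the theorem. We may assume that it is small.

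We first compare different ways of measuring the density. Let $f(|x|^2,z)$ be a fixed $C^2$ function supported in $B_5$, with integral zero over $\mathbb R^2\times\mathbb R^{m-2}$. Integrating first in $z$ and then in $|x|^2$, we write $f$ on $\mathbb R^m$ as the divergence of $A_0x+\sum A_ie_i$. The coefficients are $C^1$ functions of $(|x|^2,z)$ supported in $B_{10}$.

On $\mathbb R^N$, the same field has $\operatorname{div}_T=f+O(|X^\perp|^2+\sum_{i\ge1}|e_i^\perp|^2)$. Thus $\int f\,d\mu=O(\delta_0^2)$. In particular, uniformly for $|t'|\le\frac1{10}$,
$$W_{1/10,t'}(S)=2\pi\,\Theta(0,1)+O(\delta_0^2).$$

By the weak maximal inequality in $t$, (A) and (B) hold with $\delta=C\delta_0$ after a small translation in $z$ and a dilation close to the identity. The comparison above also covers this change. By Lemma 2.2, $W_*(S)=2\pi\Theta(0,1)+O(M\delta^2)$.

Proposition 4.1 and Lemma A.2 now give $\operatorname{dist}(\Theta(0,1),\mathcal D)\le C\delta_0^{1+\theta'}$, for a finite set $\mathcal D$ and some $\theta'\in(0,1)$. Take $2-\theta=2/(1+\theta')$. ∎

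## 5. Consequences of the Łojasiewicz inequality

The drop of $\Theta$ at one point controls only the first term on the right in Theorem 1.2. The other terms are controlled by the drops at $m-2$ further points in general position. We first show that such points exist at a positive proportion of scales.

Let $\mathbb P$ be a compactly supported probability measure on $\mathbb R^N$, with $\mathbb P(B_r)\le Cr^s$ for all balls and some $s>m-3$. An $A$-adic cube of side $\ell$ is *spread* if, for every affine $(m-3)$-plane, more than a fraction $\beta$ of its mass lies farther than $\ell/A$ from the plane.

**Lemma 5.1.** *There are $c,\beta>0$ and an arbitrarily large integer $A$ with the following property. Outside a set of $\mathbb P$-measure at most $C2^{-n}$, at least $cn$ of the cubes of generations $1,\dots,n$ containing a given point are spread.*

*Proof.* In a cube that is not spread, at most $CA^{m-3}$ of the subcubes carry all but a fraction $\beta$ of the mass. The points that miss these subcubes at least $cn$ times have measure at most $2^n\beta^{cn}$.

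The other points with fewer than $cn$ spread cubes lie in at most $C(CA^{m-3+2cN})^n$ cubes of generation $n+1$. Each has measure at most $CA^{-sn}$. Choose $c$ with $m-3+2cN<s$, then $A$ large, and then $\beta$ small. ∎

*Proof of Theorem 1.1.* The statement is local. By upper semicontinuity of the density, we may fix $\Lambda$ so that Theorem 1.2 applies at all points and all small scales under consideration. Fix $\alpha>0$ with $1+2\alpha<1/(1-\theta)$.

*(i) Reduction to a decay estimate.* If $\Theta(p)\notin\mathcal D$, then by Theorem 1.2 no tangent cone at $p$ has an $(m-2)$-dimensional spine. These points form a set of dimension at most $m-3$.

Fix $\Theta_0\in\mathcal D$. We claim that, outside a set of dimension at most $m-3$, each point of density $\Theta_0$ satisfies
$$\Theta(p,r)-\Theta_0=O\big(|\ln r|^{-1-2\alpha}\big).\tag{5.1}$$
Otherwise, Frostman's lemma gives a measure $\mathbb P$ as above, supported in the Borel set where (5.1) fails. After restricting $\mathbb P$ and dilating, we may assume that $\Theta_0$ is the element of $\mathcal D$ nearest to $\Theta(p,r)$, for all $p\in\operatorname{spt}\mathbb P$ and $r\le1$. Put
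$$\mathcal E_k(p)=\Theta(p,A^{-k})-\Theta_0,\qquad d_k=\mathcal E_{k-1}-\mathcal E_k,\qquad\bar{\mathcal E}_k=\int\mathcal E_k\,d\mathbb P .$$

*(ii) Discrete decay.* Let $p_0\in\operatorname{spt}\mathbb P$ lie in a spread cube of side $\ell=A^{-k}$, and let $\bar d$ be the $\mathbb P$-average of $d_k$ over this cube. By Chebyshev's inequality, we can choose $p_1,\dots,p_{m-2}$ in the cube with $d_k(p_i)\le\bar d/\beta$, each farther than $\ell/A$ from the affine span of the previous points.

We have $(p_i-p_0)^\perp=(X-p_0)^\perp-(X-p_i)^\perp$. For large $A$, Theorem 1.2 and (1.2) therefore give
$$\mathcal E_k(p_0)^{2-\theta}\le C\big(d_k(p_0)+\bar d\big).$$

Integrate this over the spread cubes and sum over $k>n$. The right side becomes $C\bar{\mathcal E}_n$. Fix an integer $h\ge2/c$. By Lemma 5.1, all points outside a set of measure $C2^{-n}$ lie in at least $n$ spread cubes of generations in $(n,hn]$. Since $\mathcal E_k$ decreases,
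$$\bar{\mathcal E}_{hn}\le C\big(\bar{\mathcal E}_n/n\big)^{1/(2-\theta)}+C2^{-n}.$$

Along $n=h^i$, the numbers $x_i=n^{1/(1-\theta)}\bar{\mathcal E}_n$ thus satisfy $x_{i+1}\le Cx_i^{1/(2-\theta)}+C$. So they are bounded. By the Borel–Cantelli lemma and monotonicity, (5.1) holds $\mathbb P$-almost everywhere. This contradiction proves the claim.

*(iii) Convergence.* Let $p$ satisfy (5.1), and let $\varphi\in C_c^1(B_1)$. Test (1.1) with $\varphi(\frac{X-p}r)(X-p)$. By the Cauchy–Schwarz inequality and (1.2),
$$\Big|r\partial_r\Big(r^{-m}\int\varphi\Big(\frac{X-p}r\Big)d\mu\Big)\Big|\le C\|\nabla\varphi\|_\infty\big(\Theta(p,4r)-\Theta(p,2r)\big)^{1/2}.$$
Integrate against $dr/r$ over $n\le|\ln r|\le2n$. By (5.1), the result is at most
$$C_p\|\nabla\varphi\|_\infty\,(n\cdot n^{-1-2\alpha})^{1/2}=C_p\|\nabla\varphi\|_\infty\,n^{-\alpha}.$$
Summing over dyadic $n$ shows that the rescaled weights converge at the stated rate. An integral varifold is determined by its weight, so the tangent cone is unique. ∎

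## 6. Perturbation

Both theorems extend to integral varifolds whose first variation is given by a mean curvature $H\in L^q_{\rm loc}(\mu)$ with $q>m$.

In Theorem 1.2, assume $\|H\|_{L^q}\le1$, and add $\int_{B_{10}}|H|\,d\mu$ to the right side. The constants may now depend on $q$. The upper and lower mass bounds still hold. Replace $v^2$ by $v^2+|H|$ throughout Sections 2–4.

Then (2.4) and (2.5) are unchanged. Estimate (2.3) acquires the term $C\int|\zeta|v^2|Y|$. In each application, $|Y|$ obeys the bound already used for $|\nabla Y|$, so this term changes nothing. The blow-up limits are stationary by (B). The rest of the proof is identical.

In Section 5, (1.2) acquires an error bounded by
$$Cr^{1-m}\int_{B_r(p)}|H|\,d\mu\le Cr^{1-m/q}.$$
Replace $\Theta(p,r)$ by $\Theta(p,r)+C'r^{1-m/q}$, with $C'$ large. This function is monotone, and its drops also control the new terms. Hence Theorem 1.1 holds. By isometric embedding, it holds for stationary integral varifolds in any smooth Riemannian manifold.

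## Appendix

**Lemma A.1.** *A collision system on a bounded or unbounded interval has finitely many non-regular points.*

*Proof.* We use induction on $Q$. Let $\mathcal Z$ be the closed set where all $Q$ values coincide, and let $I$ be a component of its complement. Locally in $I$, the system splits into smaller ones. So it is locally piecewise affine there, and we can select continuous branches $f_1,\dots,f_Q$.

Their mean $\bar f$ is affine. The path $u=(f_i-\bar f)_i$ has $|u'|^2=E$, where $E$ is the same at all regular points. The branches meeting at a collision conserve their total slope, so $u\cdot u'$ is continuous. Thus $(|u|^2)''=2E$ on $I$.

If $E=0$, then $u$ is constant. In this case $I$ is the whole interval, and every point is regular.

Let $E>0$. Then $\mathcal Z$ has empty interior, and on $I$ we have $|u|^2=E(s-s_0)^2+c$ with $c\ge0$. So each component has at most one endpoint in $\mathcal Z$, and $\mathcal Z$ has at most one point. Moreover,
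$$\int_I\Big|\Big(\frac u{|u|}\Big)'\Big|=\int_I\frac{\sqrt{Ec}}{E(s-s_0)^2+c}\le\pi .$$
Therefore $I$ is a finite union of intervals on which $u/|u|$ is nearly constant. On each of them, $f$ splits into two parts, and the induction hypothesis applies. ∎

For the last lemma, we use three facts about sets definable in $\mathbb R_{\rm an}$, that is, globally subanalytic sets [DM].

- They have finite cell decompositions.
- Every definable family of nonempty sets has a definable selection.
- A bounded definable function of $\lambda>0$ has a convergent Puiseux expansion at $0$.

**Lemma A.2.** *Given $k\in\mathbb N$ and a rational $\kappa>0$, there are a finite set $\mathcal L$ and $\theta',\lambda_0,C>0$ with the following property. Suppose that at most $k$ geodesic arcs in $S$, with lengths in $(0,1]$, satisfy*
$$|\mathcal F(f)|\le\lambda[f]_{1/2}+\lambda^{1+\kappa}[f]_1$$
*for some $\lambda\le\lambda_0$ and all Lipschitz $f$. Then their total length is within $C\lambda^{1+\theta'}$ of $\mathcal L$.*

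*Proof.* The Whitney extension preserves both seminorms up to a constant. So we may assume the hypothesis for functions defined only on the endpoints, which is a definable condition. The set $\mathcal S$ of attained pairs $(\lambda,\text{length})$ with $\lambda\le1$ is then definable and bounded.

Let $l(\lambda)$ be a definable function with graph in $\mathcal S$. Select corresponding arcs definably, with endpoints $q_i(\lambda)$. For small $\lambda$, two endpoints coincide either identically or never. So $f(q_i)=q_i\wedge q_i'$ is well defined.

By the Puiseux expansions, there is $\theta'\in(0,\kappa]$ with $[f]_{1/2}\le C\lambda^{\theta'-1}$ and $[f]_1\le C/\lambda$. Applying the hypothesis to each component of $f$, we get
$$|l'(\lambda)|=\Big|\sum_\gamma\big\langle\omega_\gamma,f(q_\gamma^+)-f(q_\gamma^-)\big\rangle\Big|\le C\lambda^{\theta'}.$$
Hence $l(\lambda)=l(0+)+O(\lambda^{1+\theta'})$.

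Over a small interval $(0,\lambda_0)$, the set $\mathcal S$ is a finite union of graphs and of bands $\{l_1<l<l_2\}$. For a band, apply the estimate to $l_1+u(l_2-l_1)$. The choices $u=\frac13$ and $u=\frac23$ give the estimate for $l_1$ and $l_2$. The choice $u=\frac12+\lambda$ then gives $l_1(0+)=l_2(0+)$. Let $\mathcal L$ be the finite set of these limits. ∎
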